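\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\tw}{\mathsf{tw}}
\DeclareMathOperator{\pw}{\mathsf{pw}}
\DeclareMathOperator{\td}{\mathsf{td}}
\DeclareMathOperator{\hit}{\mathsf{hit}}
\DeclareMathOperator{\mass}{\mathsf{mass}}
\DeclareMathOperator{\cut}{\mathsf{cut}}
\DeclareMathOperator{\Cl}{\mathsf{Cl}}
\DeclareMathOperator{\Union}{\mathsf{Union}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}

\title{Polylogarithmic Inapproximability of Treewidth,\\ Pathwidth, and One-Shot Pebbling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
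\maketitle

\begin{abstract}
We show that the treewidth and pathwidth of $N$-vertex graphs cannot be approximated within a factor $(\log N)^c$, for an absolute constant $c>0$, unless NP has quasi-polynomial time algorithms. This matches the known algorithms up to the value of the exponent. Earlier results ruled out constant factors. The same reduction shows that for every $\epsilon>0$ it is NP-hard to distinguish pathwidth at most $\epsilon N$ from treewidth at least $(1-\epsilon)N$. The polylogarithmic bound extends to treedepth, one-shot black and black-white pebbling, interval graph completion, and minimum fill-in.

The proof amplifies a constant gap, which we take from the recent hardness proof for Uniform Sparsest Cut. Khot's quasi-random PCP can be used instead, at the price of a stronger complexity assumption.
\end{abstract}

\section{Introduction}

For many separator and layout problems, the best known approximation ratio is a power of the logarithm of the input size. Lower bounds have been much harder to find. Austrin, Pitassi and Wu \cite{APW11} ruled out every constant ratio for treewidth, pathwidth and one-shot pebbling, assuming the Small Set Expansion (SSE) Conjecture of \cite{RS10}. For the width parameters, this assumption has just been removed. OpenAI \cite{OAI26} proved that Uniform Sparsest Cut is NP-hard to approximate within any constant, and Bonnet \cite{Bon26} deduced the same for treewidth, pathwidth and many related parameters.

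These results leave open whether the ratio has to grow like a power of the logarithm, or whether, say, an $O(\log\log N)$-approximation exists. In this paper we show that a power of the logarithm is necessary. Our main contribution is a reduction that turns one fixed constant gap into a gap of $q$, for any $q$, while raising the size of the instance only to a power polynomial in $q$.

A word on the starting gap is in order. Theorems~\ref{thm:main} and~\ref{thm:polylog} take it from a lemma of \cite{Bon26}, which is extracted from \cite{OAI26}. Both are recent preprints. We quote the lemma as Theorem~\ref{thm:cutgap} and do not reprove it. Theorem~\ref{thm:subexp} is independent of both preprints.

\subsection{Width Parameters of Graphs}

The treewidth $\tw(G)$ and the pathwidth $\pw(G)$ govern the cost of dynamic programming on a graph $G$. They satisfy $\tw(G)\le\pw(G)<|V(G)|$. The main theorem of \cite{APW11} states that for each $\alpha>1$ there is a $c>0$ for which it is SSE-hard to tell $\pw(G)\le c|V|$ from $\tw(G)\ge\alpha c|V|$. We move the two thresholds to the opposite ends of their range, and we bound the cost of doing so.

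\begin{theorem}\label{thm:main}
There is a constant $C$ such that, given a 3-CNF formula of size $n\ge2$ and an integer $q\ge2$, one can construct in deterministic time $n^{q^C}$ a graph $G=(V,E)$ with the following properties.
\begin{description}
\item[Yes] If the formula is satisfiable, then $\pw(G)\le |V|/q$.
\item[No] If the formula is unsatisfiable, then $\tw(G)\ge(1-1/q)|V|$.
\end{description}
In particular, for every $\epsilon>0$ it is NP-hard to distinguish $\pw(G)\le\epsilon|V|$ from $\tw(G)\ge(1-\epsilon)|V|$.
\end{theorem}

Since the exponent is polynomial in $q$, we may let $q$ grow with $n$.

\begin{theorem}\label{thm:polylog}
There is a constant $c>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$, neither the treewidth nor the pathwidth of $N$-vertex graphs can be approximated within a factor $(\log N)^c$ in polynomial, or even quasi-polynomial, time.
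\end{theorem}

Treewidth can be approximated within $O(\sqrt{\log\tw(G)})$ \cite{FHL08}, and pathwidth within $O(\log N)$ \cite{Ana26}. Under the assumption of Theorem~\ref{thm:polylog}, the best achievable ratio for each is therefore $(\log N)^{\Theta(1)}$.

The reduction can also start from the quasi-random PCP of Khot \cite{Kho06}.

\begin{theorem}\label{thm:subexp}
Suppose that $\mathrm{SAT}\notin\mathrm{BPTIME}(2^{n^\delta})$ for some $\delta>0$. Then there is a $c>0$ such that neither treewidth nor pathwidth has a polynomial time $(\log N)^c$-approximation.
\end{theorem}

\subsection{Pebbling and Completion Problems}

One-shot black pebbling, or register sufficiency, asks how much memory is needed to evaluate a directed acyclic graph (DAG) without recomputing any value. This problem, its black-white variant, and Interval Graph Completion all have polylogarithmic approximations \cite{APW11,CHKR10}. Our instances give lower bounds of that form.

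\begin{theorem}\label{thm:others}
Theorems~\ref{thm:polylog} and~\ref{thm:subexp} also hold for treedepth, one-shot black pebbling, one-shot black-white pebbling, Interval Graph Completion and Minimum Fill-In. Each of these problems is also NP-hard to approximate within any constant.
\end{theorem}

\subsection{The Connection: Sets That Meet Few Blocks}

All of these results pass through one problem on set systems. We are given a set $X$ of items and a list of subsets of $X$, called blocks. For $U\subseteq X$, let $\mu(U)$ be the fraction of items that lie in $U$, and let $\hit(U)$ be the fraction of blocks that meet $U$. The quantity of interest is
\begin{equation}\label{eq:Lambda}
\Lambda=\min_{\emptyset\ne U\subseteq X}\frac{\hit(U)}{\sqrt{\mu(U)}}.
\end{equation}
It has two useful properties. It is multiplicative under products of set systems, so any constant gap can be amplified. It also controls concentration of measure in a certain graph on tuples of items, and through that the treewidth of the graph.

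\subsection{Previous Work}

Bodlaender et al.\ \cite{BGHK95} ruled out additive approximations for treewidth and pathwidth. The SSE-based results of \cite{APW11} build on Raghavendra, Steurer and Tulsiani \cite{RST12}. Under $\mathrm P\ne\mathrm{NP}$ alone, Bonnet first excluded a ratio of $1.00005$ for treewidth \cite{Bon24} and then every constant \cite{Bon26}. The latter result holds on cubic graphs. It also covers treedepth, Interval Graph Completion, cutwidth and Minimum Linear Arrangement. We obtain nothing new for cubic graphs or for the last two problems. The reduction of \cite{OAI26} fixes the gap in advance and states no bound on how its exponent depends on the gap. We know of no earlier lower bound with an explicit growing ratio for treewidth or pathwidth under a standard assumption.

Several of our ingredients have precedents. The reduction of \cite{OAI26} uses conjunctions of many independent predicates, and scores that add up many rare predicates. Our products and our counting function $F$ are modelled on these two ideas. Passing from a family of sets to a width or pebbling instance follows the incidence constructions of \cite{APW11}. The soundness proof adapts Marton's coupling proof of concentration of measure \cite{Mar86}. The reweighting and padding in Lemma~\ref{lem:seed} follow Rashkovits \cite{Ras26}, who used them for Densest $k$-Subgraph. Minimizing $\hit(U)$ for a given $\mu(U)$ is the Minimum $k$-Union problem \cite{CDM17}. Finally, Manurangsi \cite{Man17} derived from the SSE Conjecture a gap for balanced bicliques whose No case has the same form as our Lemma~\ref{lem:sound}.

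\subsection{Organization}

Section~\ref{sec:defs} contains definitions and the results we quote. Section~\ref{sec:overview} outlines the reductions. Section~\ref{sec:systems} establishes a large gap for $\Lambda$. Section~\ref{sec:tw} turns it into a gap for treewidth and proves Theorems~\ref{thm:main}--\ref{thm:subexp}. Section~\ref{sec:others} proves Theorem~\ref{thm:others}, and Section~\ref{sec:conclusion} lists open problems.

\section{Definitions and Preliminaries}\label{sec:defs}

\subsection{Treewidth, Pathwidth, and Treedepth}

A \emph{tree decomposition} of $G=(V,E)$ assigns a \emph{bag} of vertices to each node of a tree. The bags containing any given vertex must form a nonempty subtree, and the two ends of each edge must share a bag. Its width is the largest bag size minus one. The least possible width is $\tw(G)$, and the least possible width when the tree is a path is $\pw(G)$.

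The \emph{treedepth} $\td(G)$ is the least height, counted in vertices, of a rooted forest on $V$ in which every edge of $G$ joins a vertex to one of its ancestors. It satisfies $\td(G)>\tw(G)$. For any $Z\subseteq V$, it is at most $|Z|$ plus the size of the largest component of $G-Z$.

\subsection{Pebbling and Completion Problems}

In \emph{black pebbling} of a DAG, a pebble may be placed on a node whose predecessors all hold pebbles, and may be removed at any time. \emph{Black-white pebbling} also has white pebbles. These may be placed at any time, but removed only when all predecessors hold pebbles. A strategy starts and ends with no pebbles and must pebble every sink. It is \emph{one-shot} if no node is pebbled twice. Its cost is the largest number of pebbles in use at once.

\emph{Interval Graph Completion} asks for the least number of edges in an interval supergraph of $G$. \emph{Minimum Fill-In} asks for the least number of edges whose addition makes $G$ chordal.

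\subsection{Set Systems and the Starting Gap}

A \emph{set system} $H=(X,\cE)$ consists of a nonempty finite set $X$ of items and a nonempty list $\cE$ of blocks $e\subseteq X$. The list may contain repetitions, and we treat its entries as distinct. We write $|H|=|X|+|\cE|$, and define $\mu$, $\hit$ and $\Lambda(H)$ as in \eqref{eq:Lambda}. Taking $U=X$ shows that $\Lambda(H)\le1$.

\begin{defn}
Fix rationals $0<\gamma<p_0\le1$ and $0<s\le1-\gamma$. Given a set system, the problem $\Union(p_0,s,\gamma)$ is to distinguish the following cases.
\begin{description}
\item[Yes] Some $S\subseteq X$ has $\mu(S)\ge p_0$ and $\hit(S)\le s$.
\item[No] Every $U\subseteq X$ with $\mu(U)\ge p_0-\gamma$ has $\hit(U)\ge s+\gamma$.
\end{description}
\end{defn}

We need this problem to be hard for just one choice of the three constants. Either of the next two theorems provides such a choice.

\begin{theorem}[{\cite[Lemma 3]{Bon26}, from \cite{OAI26}}]\label{thm:cutgap}
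Let $\eta=1/40000$. For every integer $h\ge1$ there is a constant $W$ and a polynomial time reduction with the following properties. It maps a 3-CNF formula to a graph $J$ on $\nu$ vertices, with nonnegative rational edge weights of total at most $W$.
\begin{description}
\item[Yes] If the formula is satisfiable, some cut of weight at most $1$ has at least $\eta\nu$ vertices on each side.
\item[No] Otherwise, every cut with $u\nu$ vertices on one side has weight at least $hu(1-u)$.
\end{description}
\end{theorem}

\begin{theorem}[\cite{Kho06}]\label{thm:khot}
For every $\xi>0$ there is an integer $d$ and a bounded-error randomized reduction with the following properties. It maps a formula of size $n$, in time $2^{O(n^\xi)}$, to a set $\Pi$ and a list of $d$-tuples over $\Pi$. Each coordinate of a random tuple from the list is uniform on $\Pi$.
\begin{description}
\item[Yes] If the formula is satisfiable, some set of $|\Pi|/2$ elements contains at least a $\frac32 2^{-d}$ fraction of the tuples.
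\item[No] Otherwise, every such set contains at most a $\frac54 2^{-d}$ fraction of the tuples.
\end{description}
\end{theorem}

The bounds in \cite{Kho06} are $(1-O(1/d))2^{1-d}$ and $2^{-d}+2^{-20d}$, and $d$ may be taken large.

\subsection{Entropy and Couplings}

We write $\KL(P\|Q)=\sum_\omega P(\omega)\ln\frac{P(\omega)}{Q(\omega)}$. This quantity does not increase when we pass to marginals.

\begin{fact}\label{fact:hell}
If $\KL(P\|Q)\le\kappa$, then every event $T$ satisfies
\[
Q(T)-2\sqrt{\kappa Q(T)}\ \le\ P(T)\ \le\ Q(T)+2\sqrt{\kappa Q(T)}+\kappa .
\]
\end{fact}

\begin{proof}
By the triangle inequality in $\ell_2$ and then Jensen's inequality,
\[
\big(\sqrt{P(T)}-\sqrt{Q(T)}\big)^2\le\sum_\omega\big(\sqrt{P(\omega)}-\sqrt{Q(\omega)}\big)^2\le-2\ln\sum_\omega\sqrt{P(\omega)Q(\omega)}\le\kappa .
\]
Both bounds follow.
\end{proof}

The next fact is the finite case of Strassen's theorem \cite{Str65}. It also follows from max-flow min-cut.

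\begin{fact}\label{fact:strassen}
Let $P,P'$ be distributions on a finite set $\Omega$ with a symmetric relation, and let $\Gamma(U)$ be the set of elements related to some element of $U$. There is a coupling of $P$ and $P'$ whose two outcomes are unrelated with probability at most $\max_{U\subseteq\Omega}\big(P(U)-P'(\Gamma(U))\big)$.
\end{fact}

We also use the standard fact that a binomial variable of variance $v>0$ takes each value with probability at most $1/\sqrt v$.

\section{Overview of Reductions}\label{sec:overview}

We first convert the gap for $\Union$ into a constant gap for $\Lambda$. To do so we add blocks that make the ratio in \eqref{eq:Lambda} smallest near density $p_0$. We then take a $k$-fold product. The gap becomes exponential in $k$, while the density of the witness is $p_0^k$. The gap is thus a fixed power of the inverse density, and this is what leads to a power of $\log N$ in the end.

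A vertex of the final graph consists of $m$ slots and $t$ blocks. Each slot holds an item or is blank. A vertex may fill blank slots using one item from each of its blocks, and may then make a few arbitrary changes. Two vertices are adjacent if they can reach the same word in this way.

To see why $\Lambda$ is the relevant quantity, fix a set $U$ and count the slots that hold an item of $U$. For a random vertex, this count fluctuates by about $\sqrt{m\mu(U)}$. Filling blanks can move it by about $t\hit(U)$. If the second number is much smaller than the first, then sorting the vertices by their count gives a narrow path decomposition.

The main work is the converse. If $t\Lambda$ is well above $\sqrt m$, we must exclude all small separators, and not only those defined by counts. Given two large vertex sets, we generate one vertex from each, slot by slot. Whenever the two distributions for the next slot differ, we use blocks to absorb the difference. The number of blocks needed in a step is proportional to the square root of the relative entropy of that step. The total relative entropy is small because the two sets are large.

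\section{Hardness For Set Systems}\label{sec:systems}

\subsection{A Constant Gap}

We shall sometimes replace each item by several copies, and put all copies into the blocks that contained the original. Completing a set of copies to all copies of the same originals preserves $\hit$ and does not decrease $\mu$. So it is enough to check the No case on such complete sets.

\begin{lemma}\label{lem:seed}
There are constants $p_0,s,\gamma$ for which $\Union(p_0,s,\gamma)$ is NP-hard.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:cutgap} with $h=32/\eta$. We may take $W$ to be a positive integer. Let $w(J)\le W$ be the total edge weight, and put
\[
M=10^6W,\qquad \tau=3M/5,\qquad P=\tau-\eta M=\tau-25W .
\]
Give each vertex of $J$ a \emph{base mass} of $M/\nu$. Add $P$ isolated vertices of base mass $1$, and one more of base mass $2(W-w(J))$. The \emph{mass} of a vertex is its base mass plus its weighted degree. The total mass is the constant $T=M+P+2W$.

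We first describe a set system with probabilities on items and blocks. The items are the vertices, each with probability equal to its mass divided by $T$. An edge of weight $w$ is a block of probability $2w/T$. A singleton is a block whose probability is its base mass divided by $T$. Writing $\cut(U)$ for the weight of the edges leaving $U$, we have
\[
T\mu(U)=\mass(U),\qquad T\hit(U)=\mass(U)+\cut(U).
\]

In the \textbf{Yes} case, the smaller side of the cut has mass between $\eta M$ and $M/2+2W\le\tau$. Adding isolated vertices of mass $1$ gives a set $S$ with $\tau\le\mass(S)\le\tau+1$. Hence $T\hit(S)\le\tau+2$.

In the \textbf{No} case, we claim that $\mass(U)\ge\tau-1$ implies $T\hit(U)\ge\tau+3$. We may assume $\mass(U)<\tau+3$. Let $u$ be the fraction of the vertices of $J$ that lie in $U$. Then $uM\le\tau+3\le3M/4$, and
\[
uM\ge\mass(U)-P-2W\ge\eta M-1-2W\ge\eta M/2 .
\]
So $\cut(U)\ge hu(1-u)\ge h\eta/8=4$, which proves the claim.

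It remains to remove the probabilities. Let $Q$ be $4T$ times the total number of items and blocks. Replace each item or block of probability $\rho$ by $\lceil Q\rho\rceil$ copies. This changes $\mu$ and $\hit$ by at most $1/(4T)$. The result is an instance of $\Union$ with $p_0=(\tau-\frac14)/T$, $s=(\tau+\frac94)/T$ and $\gamma=1/(2T)$.
\end{proof}

\begin{lemma}\label{lem:seed2}
For every $\xi>0$ there are constants $p_0,s,\gamma$ such that SAT has a bounded-error randomized reduction to $\Union(p_0,s,\gamma)$ that runs in time $2^{O(n^\xi)}$.
\end{lemma}

\begin{proof}
The items are the tuples of Theorem~\ref{thm:khot}. Each element of $\Pi$ gives one block, consisting of the tuples in which it occurs. Put $p_0=\frac322^{-d}$, $s=\frac12$ and $\gamma=2^{-d}/(8(d+1))$. The \textbf{Yes} case is immediate.

In the \textbf{No} case, suppose $\hit(U)<\frac12+\gamma$. Then all but at most $\gamma|\Pi|$ of the elements occurring in $U$ fit into one half of $\Pi$. The remaining elements occur in at most a $d\gamma$ fraction of all tuples. So $\mu(U)\le\frac542^{-d}+d\gamma<p_0-\gamma$.
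\end{proof}

\subsection{Reduction To the Ratio $\Lambda$}

\begin{lemma}\label{lem:ratio}
Fix $p_0,s,\gamma$. There are rationals $r_0\in(0,1]$ and $g>1$, and a polynomial time map from instances $H$ of $\Union(p_0,s,\gamma)$ to set systems $H'$, with the following properties.
\begin{description}
\item[Yes] Some set $S$ of items of $H'$ has $\mu(S)=p_0$ and $\hit(S)\le r_0$.
\item[No] $\Lambda(H')\ge g\,r_0/\sqrt{p_0}$.
\end{description}
\end{lemma}

\begin{proof}
By copying all items equally often, we may assume that $p_0|X|$ is an integer. Put $\zeta=\gamma/4$, $\omega=p_0\zeta^2/2$ and $Z=p_0+1+\omega$. The system $H'$ has the same items as $H$. A random block of $H'$ is all of $X$ with probability $p_0/Z$, a uniform singleton with probability $1/Z$, and a uniform block of $H$ with probability $\omega/Z$. These probabilities are rational constants, so a list of length $O(|X||\cE|)$ realizes the distribution. For nonempty $U$,
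\[
Z\hit_{H'}(U)=p_0+\mu(U)+\omega\hit_H(U).
\]

In the \textbf{Yes} case, shrink the witness to density exactly $p_0$. It then satisfies $\hit_{H'}(S)\le r_0:=(2p_0+\omega s)/Z$.

In the \textbf{No} case, let $U$ be nonempty and put $x=\sqrt{\mu(U)/p_0}$. Then
\[
\frac{Z\hit_{H'}(U)}{x}=2p_0+p_0\frac{(x-1)^2}{x}+\omega\frac{\hit_H(U)}{x}.
\]
If $|x-1|>\zeta$, the middle term is at least $p_0\zeta^2/2=\omega$. Otherwise $\mu(U)\ge p_0(1-2\zeta)\ge p_0-\gamma$, and the last term is at least $\omega(s+\gamma)/(1+\zeta)\ge\omega(s+3\gamma/4)$. In both cases the right side is at least $2p_0+\omega(s+3\gamma/4)$. We take $g$ to be the ratio of this number to $2p_0+\omega s$.
\end{proof}

\subsection{Products}

The product $H\otimes H'$ has item set $X\times X'$. It has one block $e\times e'$ for each pair $(e,e')\in\cE\times\cE'$. Both $\mu$ and $\hit$ are multiplicative on product sets. The next lemma shows that other sets do no better. Its proof is the usual tensorization argument for norm inequalities.

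\begin{lemma}\label{lem:product}
$\Lambda(H\otimes H')\ge\Lambda(H)\Lambda(H')$.
\end{lemma}

\begin{proof}
Let $f:X\to[0,\infty)$. We take norms with respect to the uniform probability measure, and let the maximum over an empty block be $0$. By the triangle inequality in $L_2$,
\begin{equation}\label{eq:functional}
\Ex_e\max_{x\in e}f(x)=\int_0^\infty\hit(\{f>a\})\,da\ge\Lambda(H)\int_0^\infty\|\mathbf 1_{f>a}\|_2\,da\ge\Lambda(H)\|f\|_2 .
\end{equation}
Now let $f$ be the indicator of a set $U\subseteq X\times X'$. Applying \eqref{eq:functional} first to $H'$ and then to $H$, we get
\[
\hit(U)\ge\Ex_e\max_{x\in e}\Ex_{e'}\max_{x'\in e'}f(x,x')\ge\Lambda(H')\Ex_e\max_{x\in e}\|f(x,\cdot)\|_2\ge\Lambda(H')\Lambda(H)\sqrt{\mu(U)}. \qedhere
\]
\end{proof}

\section{Hardness For Treewidth}\label{sec:tw}

\subsection{The Reduction}\label{sec:construction}

The input is a set system $H=(X,\cE)$, an integer $q\ge2$, and rationals $p,r\in(0,1]$ and $K\ge100q^3$ such that
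\[
\lambda:=Kr/\sqrt p\le1 .
\]
In the Yes case there will be a set of density $p$ that meets at most an $r$ fraction of the blocks. In the No case we will have $\Lambda(H)\ge\lambda$. Put
\begin{equation}\label{eq:params}
b=\Big\lceil\frac{256q}{\lambda^2}\Big\rceil,\qquad m=\Big\lceil\frac{(qb)^2}{p}\Big\rceil,\qquad t=\Big\lceil\frac{100\sqrt{mq}}{\lambda}\Big\rceil .
\end{equation}

Let $\Sigma$ consist of the items of $X$ together with $|X|$ new symbols, called \emph{blanks}. The vertex set of our graph $G$ is $V=\Sigma^m\times\cE^t$, and we write $N=|V|$. Note that $N\ge2^m\ge q$.

A \emph{word} is an element of $(X\cup\{\bot\})^m$. For a vertex $v=(y_1,\dots,y_m;e_1,\dots,e_t)$, let $\bar v$ be the word obtained from $(y_1,\dots,y_m)$ by replacing every blank with $\bot$. The \emph{cloud} $\Cl(v)$ is the set of words that can be produced from $\bar v$ as follows.
\begin{enumerate}
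\item For $j=1,\dots,t$, either do nothing, or write one item of $e_j$ into a position that holds $\bot$.
\item Then change at most $b$ positions arbitrarily.
\end{enumerate}
Two distinct vertices are adjacent in $G$ if their clouds intersect.

There are at most $N$ words. Each cloud can be computed by applying the $t+b$ operations, one at a time, to a set of words. So $G$ can be built in time $|H|^{O(m+t)}$.

\subsection{Completeness}

\begin{lemma}\label{lem:complete}
Suppose that some $S\subseteq X$ has $\mu(S)\ge p$ and $\hit(S)\le r$. For a word $z$, let $F(z)$ be the number of positions that hold an item of $S$. Then $G$ has a path decomposition $B_0,\dots,B_m$, with bags of size at most $12N/q$, such that $z\in\Cl(v)$ implies $v\in B_{F(z)}$.
\end{lemma}

\begin{proof}
Put $\sigma=\sqrt{mp}$, so that $\sigma\ge qb\ge q^2$. Let $R(v)$ be the number of blocks of $v$ that meet $S$. For a uniform vertex $v$,
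\[
\Ex R(v)\le tr\le\frac{100\sqrt q\,\sigma}{K}+1\le\frac{2\sigma}{q^2}.
\]
Call $v$ \emph{bad} if $R(v)>\sigma/q$. By Markov's inequality, at most $2N/q$ vertices are bad. If $v$ is not bad and $z\in\Cl(v)$, then
\[
|F(z)-F(\bar v)|\le R(v)+b\le2\sigma/q .
\]

Let $B_j$ consist of all bad vertices and all vertices with $|F(\bar v)-j|\le2\sigma/q$. Then $z\in\Cl(v)$ implies $v\in B_{F(z)}$, so adjacent vertices share a bag. The bags containing a given vertex form a nonempty interval. Thus we have a path decomposition.

For uniform $v$, the variable $F(\bar v)$ is binomial with $m$ trials and success probability $\mu(S)/2\in[p/2,1/2]$. Its variance is at least $\sigma^2/4$, so each value has probability at most $2/\sigma$. At most $4\sigma/q+1\le5\sigma/q$ integers lie within $2\sigma/q$ of $j$. Hence $|B_j|\le2N/q+10N/q$.
\end{proof}

\subsection{Soundness}

\begin{lemma}\label{lem:sound}
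Suppose that $\Lambda(H)\ge\lambda$, and let $A,A'\subseteq V$ each have size at least $N/q$. Then there are $v\in A$ and $v'\in A'$ whose clouds intersect.
\end{lemma}

We shall construct $v$ and $v'$ in $m$ rounds, and we begin by analyzing a single round. An \emph{outcome} is an item, a blank, or a blank with a block attached. Let $\Omega$ be the set of outcomes. Two outcomes are \emph{compatible} in any of the following cases:
\begin{itemize}
\item they are the same item;
\item neither of them is an item;
\item one is an item $x$, and the other carries a block that contains $x$.
\end{itemize}
Let $\pi$ be the uniform distribution on $\Sigma$. For $\theta\in[0,1]$, define a distribution $\pi_\theta$ on $\Omega$ as follows. Draw a symbol from $\pi$. If it is a blank, then with probability $\theta$ attach a uniform block. For a distribution $\alpha$ on $\Omega$, let $\bar\alpha$ be the distribution on $\Sigma$ obtained by dropping the block.

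\begin{claim}\label{claim:round}
Suppose that $\Lambda(H)\ge\lambda$. Let $\alpha,\alpha'$ be distributions on $\Omega$, and put
\[
d=\KL(\bar\alpha\|\pi)+\KL(\bar\alpha'\|\pi),\qquad
\theta=\min\{1,\,8\sqrt d/\lambda\},\qquad
D=\KL(\alpha\|\pi_\theta)+\KL(\alpha'\|\pi_\theta).
\]
Then $d\le D$, and some coupling of $\alpha$ and $\alpha'$ gives incompatible outcomes with probability at most $64D/\lambda^2$.
\end{claim}

\begin{proof}
The bound $d\le D$ follows by passing to marginals. If $\theta=1$, then $64D/\lambda^2\ge1$ and any coupling will do. So assume $\theta=8\sqrt d/\lambda$. Since $\lambda\le 1$, Fact~\ref{fact:strassen} shows that it is enough to prove
\begin{equation}\label{eq:hall}
\alpha(U)-\alpha'(\Gamma(U))\le3D\qquad\text{for all }U\subseteq\Omega,
\end{equation}
where $\Gamma(U)$ is the set of outcomes compatible with some outcome in $U$.

First let $U\subseteq X$. Then $\Gamma(U)$ is the disjoint union of $U$ and the set $T$ of outcomes whose attached block meets $U$. Items carry no blocks, so $\alpha(U)=\bar\alpha(U)$ and $\alpha'(U)=\bar\alpha'(U)$. As $\pi(U)=\mu(U)/2$, Fact~\ref{fact:hell} gives
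\[
\alpha(U)-\alpha'(U)\le2\sqrt{\pi(U)}\Big(\sqrt{\KL(\bar\alpha\|\pi)}+\sqrt{\KL(\bar\alpha'\|\pi)}\Big)+d\le2\sqrt{d\mu(U)}+d .
\]
On the other hand, $\hit(U)\ge\lambda\sqrt{\mu(U)}$, so
\[
\pi_\theta(T)=\theta\hit(U)/2\ge4\sqrt{d\mu(U)} .
\]
By Fact~\ref{fact:hell} again,
\[
\alpha'(T)\ge\pi_\theta(T)-2\sqrt{D\pi_\theta(T)}\ge\pi_\theta(T)/2-2D\ge2\sqrt{d\mu(U)}-2D .
\]
Subtracting this from the bound on $\alpha(U)-\alpha'(U)$ proves \eqref{eq:hall} for $U\subseteq X$. The same argument applies with $\alpha$ and $\alpha'$ exchanged.

Now suppose that $U$ contains an outcome that is not an item. Then $\Gamma(U)$ contains all such outcomes, so $U^*=\Omega\setminus\Gamma(U)$ is a subset of $X$. Compatibility is symmetric, so $\Gamma(U^*)$ is disjoint from $U$. Therefore
\[
\alpha(U)-\alpha'(\Gamma(U))\le\alpha'(U^*)-\alpha(\Gamma(U^*))\le3D
\]
by the first case.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
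We fix the coordinates of $v$ and $v'$ gradually. At any moment, let $f$ be the fraction of the completions of the partial vertex $v$ that lie in $A$. Define $f'$ in the same way for $v'$ and $A'$. Initially $f,f'\ge1/q$.

\emph{The process.} Round $i$ chooses one outcome for each of the two vertices. The symbol of the outcome is recorded in slot $i$ of that vertex. If a block is attached, it is recorded in the first unfixed block coordinate. We stop early if either vertex has all $t$ of its blocks fixed.

Let $f(\omega)$ be the value that $f$ would take after recording the outcome $\omega$. For every $\theta$, the mean of $f(\omega)$ under $\pi_\theta$ is $f$. So
\[
\alpha(\omega)=\pi_\theta(\omega)f(\omega)/f
\]
is a distribution on $\Omega$. Its marginal is $\bar\alpha(y)=\pi(y)f(y)/f$, which does not depend on $\theta$. Under $\alpha$, a block is attached with probability at most $\theta$. Define $\alpha'$ from $f'$ in the same way.

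Since the marginals do not depend on $\theta$, we can first compute $d$ from them, and then choose $\theta$ as in Claim~\ref{claim:round}. We draw the two outcomes from the coupling given by the claim. The round \emph{fails} if they are incompatible. Note that $f$ and $f'$ stay positive throughout.

\emph{The total entropy.} Let $D_i$ be the value of $D$ in round $i$, and let $D_i=0$ if the round is not played. Conditioned on the past, the expected increase of $\ln f+\ln f'$ in round $i$ is exactly $D_i$. This sum starts at $-2\ln q$ or above and never exceeds $0$. Hence
\[
\sum_{i=1}^m\Ex D_i\le2\ln q\le2q .
\]

\emph{Failures and blocks.} By Claim~\ref{claim:round}, the expected number of failed rounds is at most $128q/\lambda^2\le b/2$. In round $i$ we have $\theta\le8\sqrt{D_i}/\lambda$. By Cauchy--Schwarz, the expected number of blocks fixed in the two vertices together is at most
\[
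\frac{16}{\lambda}\sum_{i=1}^m\Ex\sqrt{D_i}\le\frac{16}{\lambda}\sqrt{2mq}\le\frac t4 .
\]
By Markov's inequality, with probability at least $1/4$ fewer than $t$ blocks are fixed and at most $b$ rounds fail. Take such a run. All $m$ rounds were played, and $f,f'>0$ at the end. So we can fix the remaining blocks in such a way that $v\in A$ and $v'\in A'$.

\emph{A common word.} If round $i$ did not fail and one of its outcomes is an item, let $z_i$ be that item. Otherwise let $z_i=\bot$. Consider a round $i$ that did not fail and has $\bar v_i\ne z_i$. Then $\bar v_i=\bot$, and $z_i$ belongs to the block of $v$ that was fixed in round $i$. Different rounds fix different block coordinates. So step~1 in the definition of the cloud can make $\bar v$ agree with $z$ outside the failed rounds, and step~2 corrects the at most $b$ other positions. Thus $z\in\Cl(v)$. By symmetry, $z\in\Cl(v')$.
\end{proof}

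The bound on treewidth now follows from a standard bramble argument.

\begin{lemma}\label{lem:tw}
If $\Lambda(H)\ge\lambda$, then $\tw(G)\ge(1-4/q)N$.
\end{lemma}

\begin{proof}
Fix a tree decomposition of $G$. Call a vertex set \emph{large} if it has at least $N/q$ vertices. By Lemma~\ref{lem:sound}, any two large sets intersect or are joined by an edge. The bags that meet a connected set form a subtree. The subtrees of the large connected sets therefore intersect pairwise. By the Helly property of subtrees, one bag $B$ meets all large connected sets. So no component of $G-B$ is large.

Suppose that $|V\setminus B|\ge3N/q$. Collect components of $G-B$ until their union first becomes large. This union has fewer than $2N/q$ vertices, so the other components also form a large set. The two sets are disjoint and have no edge between them, a contradiction. Hence $|B|-1\ge(1-3/q)N-1\ge(1-4/q)N$.
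\end{proof}

\subsection{Proofs of the Main Theorems}

Combining the lemmas gives the following amplification theorem. It does not depend on either source of the starting gap.

\begin{theorem}\label{thm:amplify}
Fix $p_0,s,\gamma$. There is a constant $C$ such that, given an instance $H$ of $\Union(p_0,s,\gamma)$ and an integer $q\ge2$, one can construct in time $|H|^{q^C}$ a graph $G$ on $N\ge q$ vertices with the following properties.
\begin{description}
\item[Yes] $\pw(G)\le N/q$.
\item[No] $\tw(G)\ge(1-1/q)N$.
\end{description}
\end{theorem}

\begin{proof}
Let $H'$, $r_0$ and $g$ be given by Lemma~\ref{lem:ratio}. We may assume that No instances exist, since otherwise the theorem is trivial. As $\Lambda\le1$ always holds, this gives $gr_0/\sqrt{p_0}\le1$.

Let $k=O(\log q)$ be the least integer with $g^k\ge100q^3$. Apply the reduction of Section~\ref{sec:construction} to the $k$-fold product of $H'$, with
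\[
p=p_0^k,\qquad r=r_0^k,\qquad K=g^k,\qquad\lambda=(gr_0/\sqrt{p_0})^k\le1 .
\]
In the \textbf{Yes} case, the set $S^k$ satisfies the hypothesis of Lemma~\ref{lem:complete}, so $\pw(G)\le12N/q$. In the \textbf{No} case, the product has $\Lambda\ge\lambda$ by Lemma~\ref{lem:product}, so $\tw(G)\ge(1-4/q)N$ by Lemma~\ref{lem:tw}.

Both $1/p$ and $1/\lambda$ are at most $q^{O(1)}$. By \eqref{eq:params}, so are $m$ and $t$. The running time is therefore $|H|^{O(k(m+t))}=|H|^{q^{O(1)}}$. Running the construction with $12q$ in place of $q$ gives the stated bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemma~\ref{lem:seed} with Theorem~\ref{thm:amplify}, and increase $C$ to absorb the first reduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
Apply Theorem~\ref{thm:main} with $q=\lceil\log n\rceil$. Then $\log N\le q^{C+1}$, and the reduction takes quasi-polynomial time. For both treewidth and pathwidth, the No threshold is $q-1$ times the Yes threshold. With $c=1/(2C+2)$ we have $(\log N)^c\le\sqrt q<q-1$ for large $n$. So a $(\log N)^c$-approximation running in quasi-polynomial time would decide 3SAT in quasi-polynomial time.
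\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subexp}]
Apply Lemma~\ref{lem:seed2} with $\xi=\delta/3$. Let $C$ be the constant of Theorem~\ref{thm:amplify} for the resulting $p_0,s,\gamma$, and take $q=\lceil n^{\xi/C}\rceil$. The whole reduction runs in time $2^{O(n^{2\xi})}$, and $\log N=O(q^{2C})$. With $c=1/(5C)$ we have $(\log N)^c<q-1$ for large $n$. A polynomial time $(\log N)^c$-approximation would therefore put SAT in $\mathrm{BPTIME}(2^{n^\delta})$.
\end{proof}

\section{Hardness For Pebbling and Completion Problems}\label{sec:others}

\begin{proof}[Proof of Theorem~\ref{thm:others}]
Let $G$ be the graph of Theorem~\ref{thm:amplify}, with $q$ large. For each problem we give an instance of size $N^{O(1)}$ with a gap of $\Omega(\sqrt q)$. Taking $q$ constant then gives NP-hardness. The two preceding proofs give the polylogarithmic bounds, after decreasing $c$.

\emph{One-shot black pebbling.} Form a DAG whose nodes are the vertices of $G$ and the words. It has an arc from $v$ to $z$ whenever $z\in\Cl(v)$. In the Yes case, go through the bags of Lemma~\ref{lem:complete} in order, keeping pebbles on the current bag. At bag $B_j$, pebble and at once unpebble each word $z$ with $F(z)=j$. This strategy is one-shot and costs $O(N/q)$.

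Conversely, in any one-shot strategy each vertex of $G$ holds a pebble during exactly one interval of time. Two vertices whose clouds share a word both hold pebbles when that word is pebbled. So the successive sets of pebbled vertices form a path decomposition of $G$. In the No case the cost is therefore at least $N/2$.

\emph{One-shot black-white pebbling.} Take the DAG with a node for each vertex and each edge of $G$, and arcs from each vertex to its incident edges. By Lengauer \cite{Len81}, its one-shot black-white cost is within an additive constant of the vertex separation number of $G$. That number equals $\pw(G)$ \cite{Kin92}.

\emph{Treedepth.} In the No case, $\td(G)>\tw(G)\ge N/2$. In the Yes case, take a path decomposition with bags of size at most $2N/q$, and order the vertices by the first bag that contains them. Split this order into consecutive pieces of $\lceil N/\sqrt q\rceil$ vertices, with the last piece possibly smaller. There are at most $\sqrt q$ boundaries between pieces. At each boundary, the earlier vertices that have a later neighbor all lie in one bag, namely the first bag of the next vertex. After deleting these bags, every component lies inside one piece. Hence $\td(G)\le4N/\sqrt q$.

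\emph{Interval Graph Completion and Minimum Fill-In.} In the Yes case, turning each bag into a clique gives an interval supergraph with at most $N^2/q$ edges. This supergraph is also chordal. In the No case, every chordal supergraph has a clique on at least $\tw(G)+1\ge N/2+1$ vertices, and so has at least $N^2/8$ edges. This is the required gap for Interval Graph Completion. For Minimum Fill-In we may assume that $G$ has at most $N^2/q$ edges, since otherwise we know that we are in the No case. The No case then needs at least $N^2/8-N^2/q$ added edges.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:conclusion}

We have shown that treewidth and several related problems are hard to approximate within a power of the logarithm. The reduction needs only one constant gap for $\Union$. Any other proof of such a gap can be substituted for the two that we used.

Several questions remain.

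\begin{enumerate}
\item Our exponent $c$ depends on the starting gap and is very small. Is the ratio $\sqrt{\log N}$ optimal for treewidth?
\item For growing $q$, the reduction takes superpolynomial time. Can a growing ratio be excluded assuming only $\mathrm P\ne\mathrm{NP}$? This seems to require derandomizing both the product and the choice of slots.
\item Our graphs have large degree, and the proof relies on vertex separators. Does a polylogarithmic lower bound hold for Uniform Sparsest Cut, cutwidth and Minimum Linear Arrangement, or for the treewidth of cubic graphs?
\end{enumerate}

\end{document}
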